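\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{definition}{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cD}{\mathcal D}
\newcommand{\sS}{\mathsf S}
\newcommand{\ph}{\varphi}

\title{Universality of the Localization Length for One-Dimensional Random Band Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the bulk eigenvectors of real symmetric random band matrices of bandwidth $W$ are exponentially localized at the scale $W^2$, with no regularity assumption on the entries and no block structure. In particular, the entries may be random signs. For homogeneous variance profiles we also determine the decay length, by matching upper and lower bounds on the eigenvectors. At energy $E$ it is asymptotic to $(4-E^2)\cD$, where $\cD$ is the diffusion constant of the profile.
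\end{abstract}
\maketitle

\section{Introduction}
\subsection{Model and Results}
Let $\mathbb L$ be the path $\{1,\dots,n\}$ or the cycle $\mathbb Z/n\mathbb Z$, with graph distance $|x-y|$, and let $2\le W\le n$. We study the real symmetric matrix
\[
H_{xy}=\sqrt{S_{xy}}\,X_{xy},\qquad x,y\in\mathbb L,
\]
where the $X_{xy}=X_{yx}$ have mean $0$ and variance $1$, and are independent up to symmetry.

\begin{definition}[$M$-Admissible]
A symmetric matrix $S$ is an $M$-admissible profile if
\begin{gather}
\sum_yS_{xy}=1\quad\text{for every }x,\label{eq:rows}\\
\frac1{MW}1_{|x-y|\le W/M}\le S_{xy}\le\frac MW1_{|x-y|\le W}.\label{eq:band}
\end{gather}
\end{definition}

Two examples on the cycle are the \emph{proper band} profile $S_{xy}=(2W+1)^{-1}1_{|x-y|\le W}$ and the \emph{block} profile. In the latter the sites form blocks of size $W_0=W/2$, and $S_{xy}=1/(3W_0)$ when $x,y$ lie in equal or adjacent blocks. For an eigenvector $\psi$, we let $x_\psi$ be a site at which $|\psi|$ is maximal.

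\begin{theorem}\label{thm:main}
Let $M,D,\mu\ge1$ and $\kappa>0$, and let $S$ be $M$-admissible. There are an absolute constant $c_0>0$ and an exponent $p=p(M,D)$ with the following property. Suppose that either
\begin{enumerate}
\item[(a)] $n\le W^M$ and $\E|X_{xy}|^p\le\mu$ for all $x,y$, or
\item[(b)] $n\le\exp(W^{c_0})$ and $\E e^{|X_{xy}|/\mu}\le2$ for all $x,y$.
\end{enumerate}
Then with probability at least $1-n^{-D}$, every normalized eigenvector $\psi$ of $H$ with eigenvalue $|\lambda|\le2-\kappa$ satisfies
\[
|\psi(x)|\le n^Ce^{-c|x-x_\psi|/W^2}\qquad\text{for all }x\in\mathbb L.
\]
Here $C,c>0$ depend only on $M,D,\mu,\kappa$.
\end{theorem}

Drogin \cite{Dr1} proved localization at this scale for block tridiagonal matrices whose entries have positive $C^2$ densities $\phi$ with $(\log\phi)''$ bounded. He listed singular distributions and proper band matrices as open problems. Theorem \ref{thm:main} settles both in the bulk. Together with the delocalization theorem of Erd\H os and Riabov \cite{ER}, it places the transition at $W=n^{1/2+o(1)}$ for, say, the block profile with random signs.

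Some restriction on $n$ is necessary. In the block model with random signs, two given rows in one block coincide with probability at least $e^{-CW}$. If $n\ge e^{C'W}$, this is likely to happen at two places a distance $n/4$ apart, and $\ker H$ then contains a vector with two distant peaks of equal height.

Our second result identifies the rate of decay. A profile on the cycle is \emph{homogeneous} if its periodic lift to $\mathbb Z$ admits a function $\chi$ with $S\chi=\chi$ and $|\chi(x)-x|\le MW$. The current
\[
\cD:=\sum_{u<x\le w}S_{uw}\big(\chi(w)-\chi(u)\big)
\]
is then independent of $x$, and we put
\[
\xi(E):=(4-E^2)\,\cD.
\]
Translation invariant profiles are homogeneous, with $\chi(x)=x$ and $\cD=\frac12\sum_kk^2S_{0k}$. Thus $\cD=W(W+1)/6$ for the proper band. For the block profile, $\chi(x)$ is the center of the block of $x$, and $\cD=W_0^2/3$.

\begin{theorem}\label{thm:sharp}
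In the setting of Theorem \ref{thm:main}, let $S$ be a homogeneous profile on the cycle and let $\epsilon>0$. With probability at least $1-n^{-D}$, every normalized eigenvector $\psi$ with eigenvalue $|\lambda|\le2-\kappa$ satisfies
\begin{equation}\label{eq:upper}
|\psi(x)|\le n^Ce^{-(1-\epsilon)|x-x_\psi|/\xi(\lambda)}\qquad\text{for all }x,
\end{equation}
and, whenever $CW^2\log n\le|x-x_\psi|\le\min(W^{2+2c_0},n/8)$,
\begin{equation}\label{eq:lower}
\max_{|y-x|\le W}|\psi(y)|\ge e^{-(1+\epsilon)|x-x_\psi|/\xi(\lambda)}.
\end{equation}
Here $C$ depends only on $M,D,\mu,\kappa,\epsilon$.
\end{theorem}

If the diagonal entries have bounded densities, the restriction on $n$ disappears, and we obtain a correlator bound of the form proved in \cite{Dr1}.

\begin{theorem}\label{thm:density}
Let $\mathbb L$ be a path of any length. Assume \eqref{eq:band}, and assume \eqref{eq:rows} for the rows at distance more than $W$ from the endpoints. Suppose the $X_{xx}$ have densities bounded by $M$, and $\E|X_{xy}|^p\le M$ for a sufficiently large absolute constant $p$. Then, for $W\ge C$, the normalized eigenpairs $(\psi_j,\lambda_j)$ satisfy
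\[
\E\sum_{j:|\lambda_j|\le2-\kappa}|\psi_j(x)||\psi_j(y)|\le W^Ce^{-c|x-y|/W^2},
\]
where $C,c>0$ depend only on $M$ and $\kappa$.
\end{theorem}

These theorems do not contain all of \cite{Dr1}. That paper includes the spectral edges and small $W$, needs only four moments, and does not normalize the rows.

All three results come from one estimate at a single energy. Fix a small absolute constant $\delta>0$. A \emph{wire} of length $N\le W^{2+\delta}$ is a matrix $H$ as above on the path $\{1,\dots,N+W\}$, such that \eqref{eq:band} holds, \eqref{eq:rows} holds for the first $N$ rows, and $|X_{xy}|\le W^\delta$. For $z=E+i\eta$, let $m$ solve $-1/m=z+m$ with $\im m>0$. We keep the first $x\le N$ rows and replace the others by a mean-field \emph{lead}:
\begin{equation}\label{eq:lead}
G^{(x)}:=\big(H_{[1,x]}-z-\Sigma^{(x)}\big)^{-1},\qquad\Sigma^{(x)}_{yy'}:=\delta_{yy'}\,m\sum_{w>x}S_{yw},\qquad F_a^{(x)}:=\im G_{aa}^{(x)}.
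\end{equation}
Let $p_x$ be the probability that the Markov chain with transition matrix $S$, started at $1$, first enters $[x,\infty)$ at the site $x$.

\begin{theorem}\label{thm:single}
Consider a wire with $W\ge C$. Let $|E|\le2-\kappa$, $0\le\eta\le1/W$ and $a\le x\le N$. There is an event $\Omega$ with $\Prob(\Omega^c)\le Ce^{-cW^\delta}$ on which $G^{(x)}$ exists and $|G^{(x)}_{wa}|^2\le CF_a^{(x)}$ for $x-W<w\le x$, and such that
\[
\E\Big[\big(F_a^{(x)}\big)^s1_\Omega\Big]\le C\exp\Big(\frac{2s(s-1)}{4-E^2}\sum_{a<t\le x}p_t^2\Big).
\]
The last bound holds for $s\in[1,2]$, and also for $s\in[0,1]$ if $\eta=0$. The constants depend only on $M$ and $\kappa$.
\end{theorem}

\subsection{Background and Motivation}
Band matrices interpolate between random Schr\"odinger operators and Wigner matrices. Numerical work \cite{CMI} and the supersymmetric analysis of Fyodorov and Mirlin \cite{FM} predict a localization length proportional to $(4-E^2)W^2$, and hence a transition at $W\approx\sqrt n$. A related prediction for disordered wires is due to Dorokhov \cite{Dor} and Mello, Pereyra and Kumar \cite{MPK} (DMPK). They add thin slices one at a time and find that the transmission through a long wire is log-normal. In these theories the law of the entries plays no role. In the existing proofs of localization at polynomial scales, by contrast, its smoothness is the source of every estimate.

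\subsection{Prior Mathematical Work}
Schenker \cite{Sch} proved localization for Gaussian models when $W^8\ll n$. The exponent was lowered to $7$ by Peled, Schenker, Shamis and Sodin \cite{PSSS}, to $4$ by Chen and Smart \cite{CS} and by Cipolloni, Peled, Schenker and Shapiro \cite{CPSS}, and to $2$ by Drogin \cite{Dr1}. Delocalization for $W^2\ge n^{1+\epsilon}$ is due to Yau and Yin \cite{YY} and, for general entries and profiles, to \cite{ER}.

The work following \cite{Dr1} concerns Gaussian block models. Drogin \cite{Dr2} and Yin \cite{Yin} treat the block Anderson model, and Fan and Zou \cite{FZ} prove Poisson statistics when $W^2\log n\ll n$. Ghosal and Remy \cite{GR} describe the critical window $n\asymp W^2$ of a complex Gaussian model in terms of the DMPK diffusion. See \cite{BBD} for an earlier derivation of DMPK theory in a weak coupling limit.

For singular distributions and fixed width, localization is known through Furstenberg theory \cite{CKM,KLS,MS}, and lower bounds on eigenfunctions are studied in \cite{GS}. These results are not quantitative in $W$. We know of no earlier polynomial bound on the localization length for discrete entries, and no earlier determination of the eigenvector decay rate as $W\to\infty$.

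\subsection{Proof Sketch}
The method of \cite{Sch} plays the fluctuations of $\log|G|$ against an a priori bound on $|G|$. We keep this principle, but obtain both ingredients from a martingale. In the spirit of DMPK, we reveal one row at a time and follow $F=F_a^{(x)}$, which at $\eta=0$ is the flux from $a$ into the lead. Revealing row $x$ changes $G_{aa}$, to leading order, by
\[
m\,(Y^2-\E_xY^2),
\]
where $Y$ is a linear form in the new row and $\E_x$ averages over that row. The squared entries of $G$ solve a classical diffusion equation, which gives $\E_x|Y|^2\approx p_xF/\im m$. So $F$ behaves like a geometric Brownian motion with variance $p_x^2/(\im m)^2\asymp W^{-2}$ per step. The moments of $F$ of order $s<1$ give decay, $s=1$ gives a Wegner estimate, and $s>1$ gives the lower bound \eqref{eq:lower}.

There are two difficulties. First, we need a local law at real energy in a system longer than the localization length. Such a law can hold only near the lead, and we prove it there by induction on $x$. The induction uses ideas from the delocalization literature: martingales along characteristics \cite{vSW,YY}, the $T$-equation and fluctuation averaging \cite{EKYY}, and position dependent spectral parameters \cite{BYYY}.

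Second, the drift of $F$ contains terms that are a priori as large as the variance. Most of them involve derivatives of $G_{aa}$ with respect to the lead. We show that $G_{aa}$ barely responds to a small change of the lead, and then bound these derivatives by Cauchy's estimate.

\subsection{Further Directions and Open Questions}
\begin{enumerate}
\item \textbf{Spectral edges.} The lead stops absorbing as $|E|\to2$, and we obtain nothing there.
\item \textbf{The logarithm.} Because of the prefactor, our eigenvector bounds are informative only for $n\gg W^2\log n$, although Theorem \ref{thm:single} has no such loss.
\item \textbf{Longer distances and eigenvalues.} We expect \eqref{eq:lower} to persist beyond $W^{2+2c_0}$, and the local statistics to be Poisson for singular entries. Neither is proved here.
\end{enumerate}

\subsection{Notation and Conventions}
We set
\[
\ph=W^\delta,\qquad L=\lceil\ph W\rceil,\qquad\Lambda=\ph^{11}W^{-1/2},\qquad c_0=\delta/4.
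\]
Constants $C,c>0$ may depend on the fixed parameters. The exponent in $\ph^C$, however, is always absolute, and $\delta$ is chosen so that each such factor is at most $W^{1/100}$. We take $W$ large, since for bounded $W$ Theorems \ref{thm:main} and \ref{thm:sharp} follow by enlarging $C$. Intervals consist of sites, and $u\cdot u'=\sum_yu_yu'_y$ is bilinear.

An event $\mathcal B$ holds \emph{with very high probability} (w.v.h.p.) on $\cE$ if $\Prob(\cE\setminus\mathcal B)\le Ce^{-c\ph}$. We intersect $W^{O(1)}$ such events without comment. If $X$ has independent coordinates of mean $0$ and variance $1$, bounded by $\ph$, then the Hoeffding and Hanson--Wright \cite{RV} inequalities give, for fixed complex $q$ and $B$,
\begin{equation}\label{eq:conc}
|X\cdot q|\le\ph^2\|q\|,\qquad|X\cdot BX-\Tr B|\le\ph^3\|B\|_{\HS}\qquad\text{w.v.h.p.}
\end{equation}

\section{Mean-Field Leads and the One-Step Recursion}
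In Sections 2--4 we fix a wire and $z$ as in Theorem \ref{thm:single}. Note that $|m|=1+O(\eta)$ and $\im m=\frac12\sqrt{4-E^2}+O(\eta)$. We start with two deterministic lemmas, proved in the appendix.

\begin{lemma}\label{lem:stable}
Let $x_*\le N$ and $I=[1,x_*]$. Then
\[
\big|\big((1-m^2S_I)^{-1}\big)_{yw}-\delta_{yw}\big|\le CW^{-1}e^{-c|y-w|/W}.
\]
Moreover, let $v\in\mathbb C^I$ be supported in $(x_*-W,x_*]$, with $\|v\|_\infty\le W^{-1/12}$. There are numbers $m_y$, equal to $m$ for $y>x_*$, such that for $y\in I$,
\begin{equation}\label{eq:dyson}
-\frac1{m_y}=z+v_y+\sum_wS_{yw}m_w,\qquad|m_y-m|\le C\|v\|_\infty e^{-c(x_*-y)/W}.
\end{equation}
\end{lemma}

Let $\phi_x(y)$ be the probability that the chain started at $y$ first enters $[x,\infty)$ at $x$, so that $p_x=\phi_x(1)$. For $f$ supported in $[1,x)$, define its flux by $\cJ_x(f)=\sum_{w\ge x}(Sf)(w)$.

\begin{lemma}\label{lem:walk}
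Let $2\le x\le N$.
\begin{enumerate}
\item[(i)] For $y<x$ we have $\phi_x(y)\le C/W$ and $|\phi_x(y)-p_x|\le CW^{-1}e^{-c(x-y)/W}$. If $x>W$, then $p_x\ge c/W$.
\item[(ii)] For $f$ supported in $[1,x)$,
\[
(Sf)(x)=p_x\cJ_x(f)+\sum_{w<x}\big(\phi_x(w)-p_x\big)(f-Sf)(w).
\]
\item[(iii)] Suppose that, outside $[1,W]^2$, the profile is a piece of the lift of a homogeneous profile. Then $\cD\asymp W^2$, and $\sum_{a<t\le x}p_t^2=(x-a)/\cD+O(\ph/W)$ for $1\le a\le x$.
\end{enumerate}
\end{lemma}

We will need leads slightly more general than \eqref{eq:lead}. Fix $x_*$, $v$ and $(m_y)$ as in Lemma \ref{lem:stable}. For $x\le x_*$, put
\[
\Sigma^{(x)}_y=\sum_{w>x}S_{yw}m_w,\qquad\cH^{(x)}=H_{[1,x]}-z-v-\Sigma^{(x)},\qquad G^{(x)}=(\cH^{(x)})^{-1},
\]
where $v$ and $\Sigma^{(x)}$ act as diagonal matrices. We recover \eqref{eq:lead} when $v=0$, $x_*=N$ and $m_y=m$. The Ward identity reads
\begin{equation}\label{eq:ward}
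F_y^{(x)}:=\im G^{(x)}_{yy}=\sum_{u\le x}\big(\eta+\im v_u+\im\Sigma_u^{(x)}\big)|G^{(x)}_{uy}|^2.
\end{equation}
Define
\[
\Theta_x=\sum_{u<x}S_{xu}\big(G^{(x-1)}_{uu}-m_u\big),\qquad T_x(y)=\sum_{u<x}S_{xu}|G^{(x-1)}_{uy}|^2.
\]
Our induction alternates between two events.
\begin{itemize}
\item[$\cE_x$:] $G^{(x)}$ exists, and for all $y\le x$ and $w\in(x-2L,x]$ we have $F_y^{(x)}>0$ and
\[
|G^{(x)}_{wy}-m_w\delta_{wy}|\le\Lambda\big(F_y^{(x)}\big)^{1/2}.
\]
\item[$\cP_x$:] $\cE_{x-1}$ holds, $|\Theta_x|\le W^{-1/2}$, and $T_x(y)\le\ph F_y^{(x-1)}/W$ for all $y<x$.
\end{itemize}
On $\cE_x$ we have $c\le F_w^{(x)}\le2$ for $w\in(x-2L,x]$. For $y$ far from the lead, $F_y^{(x)}$ may be tiny, and it is essential that the bounds are relative to it. Note that $\cP_x$ depends only on $H_{[1,x-1]}$.

We now add row $x$, assuming $\cP_x$. Write $G=G^{(x-1)}$, $G'=G^{(x)}$, $F_y=F_y^{(x-1)}$, $\sS=\operatorname{diag}(S_{xu})_{u<x}$ and $X=(X_{xu})_{u<x}$. The matrix $B_0=\sS^{1/2}G\sS^{1/2}$ satisfies
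\[
\|B_0\|_{\HS}^2=\sum_uS_{xu}T_x(u)\le2\ph/W.
\]
Hence $\cH^{(x-1)}+m_x\sS$, which is the restriction of $\cH^{(x)}$ to $[1,x)$, has an inverse $R$. Put
\[
B=\sS^{1/2}R\sS^{1/2}=(1+m_xB_0)^{-1}B_0,\qquad q^y=\sS^{1/2}Re_y=(1+m_xB_0)^{-1}\sS^{1/2}Ge_y.
\]
Then
\begin{gather}
\|B\|_{\HS}\le2\sqrt{\ph/W},\qquad\|q^y\|^2=\big(1+O(\sqrt{\ph/W})\big)T_x(y),\label{eq:Bq}\\
G_{yy'}=R_{yy'}+m_x\,q^y\cdot(1-m_xB)^{-1}q^{y'}.\label{eq:GR}
\end{gather}
With $Y_y=X\cdot q^y$, the Schur complement formula and \eqref{eq:dyson} give
\begin{equation}\label{eq:schur}
G'_{xx}=\frac{m_x}{1-m_x\Delta},\qquad G'_{xy}=-G'_{xx}Y_y,\qquad G'_{yy'}=R_{yy'}+G'_{xx}Y_yY_{y'},
\end{equation}
where $\Delta=Z-H_{xx}+\Theta'$ and
\[
Z=X\cdot BX-\Tr B,\qquad\Theta'=\Tr B-\sum_{u\le x}S_{xu}m_u=\Theta_x+O(\ph/W).
\]
Subtracting \eqref{eq:GR}, we get
\begin{equation}\label{eq:step}
\begin{aligned}
G'_{yy'}-G_{yy'}={}&m_x\big(Y_yY_{y'}-q^y\cdot q^{y'}\big)\\
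&+(G'_{xx}-m_x)Y_yY_{y'}-m_x^2\,q^y\cdot B(1-m_xB)^{-1}q^{y'}.
\end{aligned}
\end{equation}
Let $\cA_x$ be the event that $|\Delta|\le\ph^4W^{-1/2}$ and $|Y_y|\le\ph^2\|q^y\|$ for all $y<x$. By \eqref{eq:conc}, it has very high probability conditionally on any $H_{[1,x-1]}$ in $\cP_x$. On $\cP_x\cap\cA_x$ the matrix $G'$ exists, and the two lines on the right of \eqref{eq:step} are bounded respectively by
\begin{equation}\label{eq:sizes}
C\ph^5W^{-1}\sqrt{F_yF_{y'}}\qquad\text{and}\qquad C\ph^9W^{-3/2}\sqrt{F_yF_{y'}}.
\end{equation}

\section{Local Law at the Lead}
\begin{proposition}\label{prop:local}
With very high probability, $\cE_x$ and $\cP_x$ hold for all $x\le x_*$.
\end{proposition}

Since $\cP_1$ is trivial, this follows by induction from Lemmas \ref{lem:dynamic} and \ref{lem:close} below.

\begin{lemma}\label{lem:dynamic}
On $\bigcap_{t\le x}\cP_t$, w.v.h.p. $\cE_x$ holds, and for all $t\in[x-2L,x)$ and $y,y'\le t$,
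\begin{equation}\label{eq:slow}
|G^{(x)}_{yy'}-G^{(t)}_{yy'}|\le C\ph^{10}W^{-1/2}\big(F_y^{(t)}F_{y'}^{(t)}\big)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $t,y,y'$ and sum \eqref{eq:step} over the steps $t'\in(t,x]$. Stop just before the first step $t'$ for which $\cP_{t'}$ fails, or $F_y^{(t'-1)}>2F_y^{(t)}$, or $F_{y'}^{(t'-1)}>2F_{y'}^{(t)}$. This rule is predictable. We measure all terms in units of $(F_y^{(t)}F_{y'}^{(t)})^{1/2}$.

The first line of \eqref{eq:step} is a martingale difference. It is $O(\ph^5/W)$ w.v.h.p. and $O(W)$ always, so truncating it at the first level changes its conditional mean negligibly. By Azuma's inequality, its partial sums are at most $\ph^7W^{-1/2}$ w.v.h.p. By \eqref{eq:sizes}, the second line contributes at most $CL\ph^9W^{-3/2}\le C\ph^{10}W^{-1/2}$. Applied with $y=y'$, these bounds show that no $F_y$ doubles. Hence the sum is never stopped, and \eqref{eq:slow} follows.

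In particular, each $F_y$ changes by a factor $1+o(1)$ during the last $2L$ steps. Let $w\in(x-2L,x]$, $y\le x$ and $t=\max(w,y)$. By \eqref{eq:schur} and $\cA_t$,
\[
|G^{(t)}_{wy}-m_w\delta_{wy}|\le C\ph^4W^{-1/2}\big(F_y^{(t)}\big)^{1/2}.
\]
If $y\ge w$ we used here that $F_w$ and $F_y$ are of order one. Adding \eqref{eq:slow} gives $\cE_x$.
\end{proof}

The next lemma gains a small power of $W$ by averaging. Write $G=G^{(x)}$ and $F_y=F_y^{(x)}$. Let $\theta(u)=G_{uu}-m_u$ and $f_y(u)=|G_{uy}|^2$ for $u\le x$, and extend both by zero.

\begin{lemma}\label{lem:average}
Let $y\le x$, and let $b$ be deterministic, supported in $(x-L,x]$, with $|b_w|\le1/W$. On $\cE_x$, w.v.h.p.,
\begin{align}
\Big|\sum_wb_w\big(\theta-m_w^2S\theta\big)(w)\Big|&\le\ph^CW^{-2/3},\label{eq:av1}\\
\Big|\sum_{w\ne y}b_w\big(f_y-|m_w|^2Sf_y\big)(w)\Big|&\le\ph^CW^{-7/6}F_y,\label{eq:av2}\\
\Big|\sum_{w\ne y}b_wG_{wy}\Big|&\le\ph^CW^{-2/3}F_y^{1/2}.\label{eq:av3}
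\end{align}
\end{lemma}

\begin{proof}
Split the range of summation into $O(L/k)$ sets $J$ of size at most $k=\lceil W^{1/3}\rceil$. Since $k\Lambda=o(1)$, on $\cE_x$ the block $G_{JJ}$ is invertible, and
\begin{equation}\label{eq:GJJ}
(G_{JJ}^{-1})_{ww'}=\frac{\delta_{ww'}}{m_w}-\frac{G_{ww'}-m_w\delta_{ww'}}{m_wm_{w'}}+O(k\Lambda^2).
\end{equation}
So the restriction of $\cH^{(x)}$ to $[1,x]\setminus J$ has the inverse $\hat G=G-G_{\cdot J}G_{JJ}^{-1}G_{J\cdot}$. For $u,u'\notin J$ with $u\in(x-2L,x]$, this gives
\begin{equation}\label{eq:minor}
|\hat G_{uu'}-G_{uu'}|\le Ck\Lambda^2F_{u'}^{1/2}.
\end{equation}
For $w\in J$, and $y\notin J$, define
\[
\hat Z_w=\sum_{u,u'}H_{wu}\hat G_{uu'}H_{u'w}-\sum_uS_{wu}\hat G_{uu}-H_{ww},\qquad\hat Y_w=\sum_uH_{wu}\hat G_{uy},
\]
where $u,u'$ range over $[1,x]\setminus J$. The Schur complement formula and \eqref{eq:dyson} give
\[
(G_{JJ}^{-1})_{ww}=\frac1{m_w}+\sum_{u\le x}S_{wu}m_u-\sum_{u\in[1,x]\setminus J}S_{wu}\hat G_{uu}-\hat Z_w,\qquad\hat Y_w=-(G_{JJ}^{-1}G_{Jy})_w.
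\]
Comparing with \eqref{eq:GJJ} and \eqref{eq:minor}, we find
\begin{equation}\label{eq:decouple}
\theta(w)=m_w^2\big((S\theta)(w)+\hat Z_w\big)+O(k\Lambda^2),\qquad G_{wy}=-m_w\hat Y_w+O(k\Lambda^2F_y^{1/2}).
\end{equation}
In particular, $f_y(w)=|m_w|^2|\hat Y_w|^2+O(k\Lambda^3F_y)$.

Condition on the entries of $H$ with both indices outside $J$. These determine $\hat G$. The pairs $(\hat Z_w,\hat Y_w)$, $w\in J$, are then independent and centered. On $\cE_x$, \eqref{eq:minor} shows that the conditional variance of $\hat Y_w$ is
\[
\sigma_w^2=\sum_uS_{wu}|\hat G_{uy}|^2=(Sf_y)(w)+O(k\Lambda^3F_y)=O(\Lambda^2F_y),
\]
and that the quadratic form in $\hat Z_w$ has Hilbert--Schmidt norm $O(\Lambda)$ in the variables $X_{wu}$. Apply \eqref{eq:conc} jointly to the rows in $J$. The sums over $J$ of
\[
b_wm_w^2\hat Z_w,\qquad b_w|m_w|^2\big(|\hat Y_w|^2-\sigma_w^2\big),\qquad b_wm_w\hat Y_w
\]
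are at most $C\ph^3\sqrt k/W$ times $\Lambda$, $\Lambda^2F_y$ and $\Lambda F_y^{1/2}$, respectively. Now sum over $J$ and include the errors in \eqref{eq:decouple}. The same three quantities appear, multiplied by $C\ph(\ph^3k^{-1/2}+k\Lambda)\le\ph^CW^{-1/6}$.
\end{proof}

\begin{lemma}\label{lem:close}
Let $x<x_*$ and $\rho=W^{-1/6}+\|v\|_\infty$. On $\cE_x$, w.v.h.p.,
\begin{align}
|\Theta_{x+1}|&\le\ph^C\rho W^{-1/2},\label{eq:Theta}\\
T_{x+1}(y)&=p_{x+1}\cJ_{x+1}(f_y)+O\big(W^{-1}(\ph^C\rho F_y+1_{y>x-L})\big)\qquad(y\le x),\label{eq:T}
\end{align}
and $\cP_{x+1}$ holds.
\end{lemma}

\begin{proof}
Cut off $\theta$ and $f_y$ outside $(x-2L,x]$. This affects neither the claims nor Lemma \ref{lem:average}, and now $|\theta|\le C\Lambda$ and $f_y\le CF_y$ everywhere.

Let $I=[1,x]$ and $b=(1-m^2S_I)^{-1}(S_{x+1,u})_{u\in I}$. Then
\[
\Theta_{x+1}=\sum_{w\le x}b_w(\theta-m^2S\theta)(w),
\]
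and $|b_w|\le CW^{-1}e^{-c(x-w)/W}$ by Lemma \ref{lem:stable}. The terms with $w\le x-L$ sum to $O(e^{-c\ph})$. In the others we replace $m^2$ by $m_w^2$, at a cost $O(\|v\|_\infty\Lambda)$, and use \eqref{eq:av1}. This proves \eqref{eq:Theta}.

For \eqref{eq:T}, apply Lemma \ref{lem:walk}(ii) to $f_y$ at the site $x+1$. The weights $\phi_{x+1}(w)-p_{x+1}$ obey the same bound as $b_w$, so the terms with $w\le x-L$ sum to $O(e^{-c\ph}F_y)$. If $y>x-L$, the term $w=y$ is $O(1/W)$. For the remaining terms use \eqref{eq:av2}, together with $|m_w|^2=1+O(\rho)$ and $(Sf_y)(w)\le C\Lambda^2F_y$.

Finally, $v$ vanishes on $[1,x-W]$, so \eqref{eq:ward} and $\cE_x$ give
\[
c\,\cJ_{x+1}(f_y)\le F_y+C\|v\|_\infty W\Lambda^2F_y\le2F_y.
\]
Since $F_y\ge c$ for $y>x-L$, we conclude that $T_{x+1}(y)\le CF_y/W$. Together with \eqref{eq:Theta}, this gives $\cP_{x+1}$.
\end{proof}

\section{Proof of Theorem \ref{thm:single}}
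From now on $G^{(x)}$ refers to the unperturbed case $v=0$. Perturbed leads are used only in the following lemma.

\begin{lemma}\label{lem:cauchy}
Let $a\le x-L$, and let $A$ be a deterministic diagonal matrix supported in $(x-W,x]$, with $\|A\|\le1$. With very high probability, for all complex $|\zeta|\le W^{-1/12}$ the matrix $\cH^{(x)}-\zeta A$ is invertible and
\[
\big|\big((\cH^{(x)}-\zeta A)^{-1}\big)_{aa}-G_{aa}^{(x)}\big|\le\ph^CW^{-1/2}F_a^{(x)}.
\]
\end{lemma}

\begin{proof}
We first record a continuity property, valid for any lead. Suppose $\cE_t$ holds and $V$ is diagonal, supported in $(t-W,t]$, with $\|V\|\le W^{-3}$. The block of $G^{(t)}$ on this interval has norm $O(W)$, and the restriction of $G^{(t)}e_a$ to it has squared norm $O(WF_a^{(t)})$. By a Neumann series, $\cH^{(t)}-V$ is invertible, and the $(a,a)$ entry of the inverse is $G^{(t)}_{aa}+O(W^{-2}F_a^{(t)})$.

Fix $\zeta$. Apply Proposition \ref{prop:local} with $x_*=x$ and $v=\zeta A$, and mark the resulting objects by tildes. Then $\tilde\cH^{(x)}=\cH^{(x)}-\zeta A$. At time $t=x-L$, \eqref{eq:dyson} shows that $\tilde\cH^{(t)}-\cH^{(t)}$ is diagonal, supported in $(t-W,t]$, and of size $O(e^{-c\ph})$. Thus
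\[
\tilde G_{aa}^{(t)}=G_{aa}^{(t)}+O(W^{-2}F_a^{(t)}).
\]
Applying \eqref{eq:slow} to both $\tilde G$ and $G$ between times $t$ and $x$ proves the bound for this $\zeta$. Take a union bound over a $W^{-3}$-net of the disc. The continuity property, applied to $\tilde\cH^{(x)}$, extends the bound to all $\zeta$.
\end{proof}

Fix $a$ and consider a step $x>a+L$. We use the notation of \eqref{eq:Bq}--\eqref{eq:step}, with $F=F_a^{(x-1)}$, $q=q^a$ and $Y=Y_a$. Write $\E_x$ for expectation given $H_{[1,x-1]}$, and put
\[
U=F_a^{(x)}/F-1,\qquad\cJ=\sum_{u<x\le w}S_{uw}|G_{ua}|^2.
\]

\begin{lemma}\label{lem:drift}
There is an event $\cQ_x\subset\cP_x$ of very high probability, depending only on $H_{[1,x-1]}$, on which $|U|1_{\cA_x}\le\ph^C/W$ and
\[
\big|\E_x[U1_{\cA_x}]\big|\le\ph^CW^{-25/12}\!,\qquad\E_x[U^21_{\cA_x}]=(p_x\cJ/F)^2+O(\ph^CW^{-13/6}).
\]
\end{lemma}

\begin{proof}
Let $\kappa_{j,u}$ be the $j$th cumulant of $X_{xu}$, so that $|\kappa_{j,u}|\le\ph^C$ for $j\le6$. Let $\cQ_x$ be the event that $\cP_x$ holds, together with the following estimates at time $x-1$:
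\begin{itemize}
\item \eqref{eq:Theta} and \eqref{eq:T};
\item \eqref{eq:av3}, with $y=a$ and $b_u$ proportional to $\kappa_{3,u}S_{xu}^{3/2}$;
\item Lemma \ref{lem:cauchy}, with $A=W\sS/M$ and with $A_{uu}$ proportional to $\kappa_{4,u}S_{xu}^2$.
\end{itemize}
The bound on $U$ follows from \eqref{eq:sizes}.

\emph{Preliminary bounds.} Put $\gamma_j=q\cdot B^{j-1}q$. Near $\zeta=0$,
\[
\big((\cH^{(x-1)}+(m-\zeta)\sS)^{-1}\big)_{aa}=R_{aa}+\sum_{j\ge1}\gamma_j\zeta^j.
\]
By Lemma \ref{lem:cauchy}, the left side is holomorphic and within $\ph^CW^{-1/2}F$ of $G_{aa}$ for $|\zeta|\le W^{11/12}/(2M)$. Cauchy's estimate, applied to this function and to the second choice of $A$, gives
\begin{equation}\label{eq:gamma}
|\gamma_j|\le\ph^CW^{-1/2}\big(2MW^{-11/12}\big)^jF,\qquad\Big|\sum_u\kappa_{4,u}S_{xu}^2G_{ua}^2\Big|\le\ph^CW^{-29/12}F.
\end{equation}
For $u\in[x-W,x)$, \eqref{eq:GR} and $\cE_{x-1}$ give $R_{uu}=m+O(\Lambda)$ and $R_{ua}=G_{ua}+O(\ph F^{1/2}/W)$. Hence
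\begin{equation}\label{eq:entries}
\max|B_{uu'}|\le C/W,\qquad\max|q_u|\le\ph^CF^{1/2}/W.
\end{equation}
Using \eqref{eq:av3} and \eqref{eq:gamma} respectively, we also get
\begin{equation}\label{eq:cumulants}
\Big|\sum_u\kappa_{3,u}B_{uu}q_u\Big|\le\ph^CW^{-7/6}F^{1/2},\qquad\Big|\sum_u\kappa_{4,u}B_{uu}q_u^2\Big|\le\ph^CW^{-29/12}F.
\end{equation}

\emph{The mean.} On $\cA_x$ we have $G'_{xx}-m=m^2\Delta+m^3\Delta^2+O(\ph^CW^{-3/2})$. The variables $\Delta$ and $Y/F^{1/2}$ are always bounded by a power of $W$, so we may drop $1_{\cA_x}$ from polynomials in them. Thus \eqref{eq:step} gives
\[
\E_x\big[(G'_{aa}-G_{aa})1_{\cA_x}\big]=m^2\E_x\Delta Y^2+m^3\E_x\Delta^2Y^2-\sum_{j\ge2}m^j\gamma_j+O(\ph^CW^{-5/2}F).
\]
The series is $O(\ph^CW^{-7/3}F)$ by \eqref{eq:gamma}. Since $H_{xx}$ is independent of $X$,
\[
\E_x\Delta Y^2=\Theta'\gamma_1+\E_xZY^2,\qquad\E_x\Delta^2Y^2=(\Theta'^2+S_{xx})\gamma_1+2\Theta'\E_xZY^2+\E_xZ^2Y^2.
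\]
We have $|\Theta'|\le\ph^CW^{-2/3}$ and $|\gamma_1|\le\ph^CW^{-17/12}F$, so $|\Theta'\gamma_1|\le\ph^CW^{-25/12}F$. Next,
\[
\E_xZY^2=2\gamma_2+\sum_u\kappa_{4,u}B_{uu}q_u^2=O(\ph^CW^{-7/3}F).
\]
For the last term we use joint cumulants:
\[
\E_xZ^2Y^2=\gamma_1\E_xZ^2+2\Big(\sum_u\kappa_{3,u}B_{uu}q_u\Big)^2+\operatorname{cum}(Z,Z,Y,Y).
\]
The first two terms are $O(\ph^CW^{-7/3}F)$, by $|\E_xZ^2|\le\ph^C/W$ and \eqref{eq:cumulants}. The cumulant is a sum over the partitions of the six indices, into blocks of size at least two, that connect the four variables. The pairings contribute $8\gamma_3$. In a partition with two blocks, some factor $B_{uu'}$ must join the blocks. By \eqref{eq:Bq} and \eqref{eq:entries}, such a partition contributes at most
\[
\ph^C\sum_{u,u'}|B_{uu'}|\cdot W^{-1}\cdot W^{-2}F\le\ph^CW^{-5/2}F.
\]
The partition with one block contributes $O(\ph^CW^{-3}F)$. Taking imaginary parts proves the bound on the mean.

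\emph{The variance.} Let $V=m(Y^2-\gamma_1)$. By \eqref{eq:sizes}, $FU=\im V+O(\ph^CW^{-3/2}F)$ on $\cA_x$. Also
\[
\E_x|V|^2=|m|^2\Big(2\|q\|^4+\sum_u\kappa_{4,u}|q_u|^4\Big),\qquad\E_xV^2=m^2\Big(2\gamma_1^2+\sum_u\kappa_{4,u}q_u^4\Big).
\]
By \eqref{eq:gamma} and \eqref{eq:entries},
\[
\E_x(\im V)^2=\tfrac12\big(\E_x|V|^2-\operatorname{Re}\E_xV^2\big)=\|q\|^4+O(\ph^CW^{-5/2}F^2).
\]
Finally, $\|q\|^2=p_x\cJ+O(\ph^CW^{-7/6}F)$ by \eqref{eq:Bq} and \eqref{eq:T}.
\end{proof}

We can now prove the theorem. By \eqref{eq:ward} we have $\cJ/F\le1/\im m$, with equality if $\eta=0$. So for the stated values of $s$, Lemma \ref{lem:drift} and Taylor's theorem give, on $\cQ_x$,
\[
\E_x\big[(1+U)^s1_{\cA_x}\big]\le1+\frac{2s(s-1)}{4-E^2}\,p_x^2+\ph^CW^{-25/12}.
\]
Let $\Omega$ be the intersection of all the events $\cE_t$, $\cP_t$, $\cA_t$ and $\cQ_t$ up to the final time. Up to time $a+L$ we have $F_a\le2$ on $\Omega$, and the corresponding terms $p_t^2$ sum to $O(\ph/W)$. For the later steps we iterate the last display. The errors add up to at most $N\ph^CW^{-25/12}=o(1)$. The bound on $G^{(x)}_{wa}$ follows from $\cE_x$. \qed

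\section{Proofs of Theorems \ref{thm:main}, \ref{thm:sharp} and \ref{thm:density}}
\subsection{Reduction to Wires}
We first truncate the entries. Given $X=X_{xy}$, let $\pi=\E X^21_{|X|>\ph/2}$. Let $\mathcal B$ be the union of $\{|X|>\ph/2\}$ and an independent event of probability $\pi$. If $\pi>0$, then $\pi\le\Prob(\mathcal B)\le2\pi$ and $\E[X^2\mid\mathcal B]\le2$. On $\mathcal B$, replace $X$ by its conditional mean plus an independent sign times its conditional standard deviation. The new variable has mean $0$ and variance $1$, and is bounded by $\ph/2$. Under (a) or (b) we have $\pi\le n^{-D-4}$. So for Theorems \ref{thm:main} and \ref{thm:sharp} we may assume $|X_{xy}|\le\ph/2$.

Next, let $J$ be an interval of $\mathbb L$ with $N\le W^{2+\delta}$ sites, numbered $1,\dots,N$ in either direction and followed by at least $W$ further sites. If $J$ begins at an endpoint of the path, it is a wire. If it is preceded by at least $W$ sites, let $d_y$ be the sum of $S_{yw}$ over the sites $w$ preceding $J$. Then $0\le d_y\le1$, $d_y=0$ for $y>W$, and $\sum_yd_y\ge cW$. Add to $H$ an independent symmetric matrix with entries
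\[
\pm\Big(d_yd_w\Big/\sum_ud_u\Big)^{1/2},
\]
where the signs are independent and uniform. We call this matrix a \emph{wall}. It restores \eqref{eq:rows}, so we again have a wire, with a larger $M$. Different intervals receive independent walls.

Let $\ell=\lceil KW^2\log n\rceil$, with $K$ a large constant, and let $\ell'=\ell+2W$. We may assume $n\ge10\ell$, since otherwise the theorems hold by enlarging $C$. Let $J_a$ be the set of sites within distance $\ell$ of $a$. On the path, we orient $J_a$ away from the nearer endpoint, and extend it to that endpoint if it comes within distance $W$ of it. Let $\partial J_a$ consist of the last $W$ sites of $J_a$, together with the first $W$ if there is a wall. With $G=G^{(N)}$ for this wire at $z=E$, define
\[
\Gamma_a(E,h)=W^4\Big(h\|G\|+\max_{y\in\partial J_a}|G_{ay}|\Big).
\]
We set $\|G\|=\Gamma_a=\infty$ if $G$ does not exist. These variables are independent for disjoint $J_a$.

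Suppose $H\psi=\lambda\psi$ on $J_a$, with $|\lambda-E|\le h$. Then $\cH^{(N)}\psi|_{J_a}=(\lambda-E)\psi|_{J_a}+b$, where $b$ is supported in $\partial J_a$ and $|b(y)|\le CW\max_{|w-y|\le W}|\psi(w)|$. Applying $G$ gives
\begin{equation}\label{eq:box}
|\psi(a)|\le\Gamma_a(E,h)\max_{|y-a|\le\ell'}|\psi(y)|.
\end{equation}

Let $\beta=\ell/\xi(E)$ for Theorem \ref{thm:sharp}, and otherwise let $\beta=c_1\ell/W^2$ with $c_1$ small. By Lemma \ref{lem:walk}, the sum of $p_t^2/(4-E^2)$ over any $\ell-2W$ consecutive sites is at least $\beta-1$. Note that $\beta\asymp K\log n=o(\ph)$.

\begin{lemma}\label{lem:box}
For $|E|\le2-\kappa$, $0<h\le1$, $1\le t\le e^\beta$ and $s\in[0,1]$,
\[
\Prob\big(\Gamma_a(E,h)>th\big)\le W^C\big(t^{-1}+h^{-2s}e^{-2s(1-s)\beta}\big).
\]
\end{lemma}

\begin{proof}
We first prove the Wegner estimate $\Prob(\|G\|>t)\le W^C/t$. We may assume $t\ge W$. Moving the energy to $z=E+i/t$ changes $\cH^{(N)}$ by $O(1/t)$ in norm. So if $\|G\|>t$, then $\|G(z)\|\ge ct$, and \eqref{eq:ward} gives
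\[
\sum_yF_y^{(N)}(z)\ge t^{-1}\|G(z)\|_{\HS}^2\ge ct.
\]
The estimate now follows from Theorem \ref{thm:single} with $s=1$ and Markov's inequality.

Return to $z=E$ and work on the events $\Omega$ of Theorem \ref{thm:single}. For $y$ among the last $W$ sites, $|G_{ay}|^2\le CF_a^{(N)}$. If there is a wall, let $u$ be the restriction of $Ge_a$ to $[1,a)$. Then $\cH^{(a-1)}u$ is supported in $[a-W,a)$ and has entries $O(W\|G\|)$. Applying $G^{(a-1)}$ gives
\[
|G_{ya}|\le CW^2\|G\|\big(F_y^{(a-1)}\big)^{1/2}\qquad(y\le W).
\]
Let $F_*$ be the largest of $F_a^{(N)}$ and these $F_y^{(a-1)}$. We have shown that
\[
\Gamma_a\le W^7(1+\|G\|)(h+F_*^{1/2}).
\]
Theorem \ref{thm:single} gives $\E F_*^s1_\Omega\le CWe^{-2s(1-s)\beta}$. Combine Markov's inequality for $F_*>h^2$ with the Wegner estimate.
\end{proof}

Given a function $h(E)\in(0,1]$, the \emph{$h$-net} consists of $E_0=-2+\kappa$ and the points $E_{j+1}=E_j+h(E_j)$ that are at most $2-\kappa$. Every $|\lambda|\le2-\kappa$ is within $h(E)$ of a net point $E$, and $\sum_jh(E_j)\le5$. So an event of probability at most $h(E)n^{-D'}$ occurs somewhere on the net with probability at most $5n^{-D'}$.

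\subsection{Proof of Theorem \ref{thm:main}}
We use the two-box argument of multiscale analysis \cite{vDK}. Lemma \ref{lem:box} with $h=e^{-\beta/4}$, $t=e^{\beta/5}$ and $s=1/2$ gives
\begin{equation}\label{eq:coarse}
\Prob\big(\Gamma_a(E,h)>e^{-\beta/20}\big)\le2W^Ce^{-\beta/5}.
\end{equation}
The probability that this happens for two disjoint boxes is at most $4n^2W^{2C}e^{-2\beta/5}$, which is at most $hn^{-D-4}$ for large $K$. We may therefore assume that it happens for two disjoint boxes at no point of the $h$-net.

Let $\psi$ be a bulk eigenvector, and let $E$ be a net point within $h$ of its eigenvalue. By \eqref{eq:box} and maximality, $\Gamma_{x_\psi}\ge1$. Hence
\begin{equation}\label{eq:good}
|\psi(a)|\le e^{-\beta/20}\max_{|y-a|\le\ell'}|\psi(y)|\qquad\text{whenever }|a-x_\psi|\ge2\ell'.
\end{equation}
Let $\Psi_j$ be the maximum of $|\psi(x)|$ over $|x-x_\psi|\ge j\ell'$. Then $\Psi_j\le e^{-\beta/20}\Psi_{j-1}$ for $j\ge2$. Since $\beta/\ell'\ge c/W^2$ and $e^\beta\le n^C$, the theorem follows. \qed

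\subsection{Proof of Theorem \ref{thm:sharp}}
We may assume $\epsilon\le1/10$, and it suffices to prove both bounds with $3\epsilon$ in place of $\epsilon$. For the nets below, $\xi(E)=(1+o(1))\xi(\lambda)$ whenever $|\lambda-E|\le h(E)$.

\emph{Upper bound.} Take $h=e^{-(1-\epsilon)\beta}$, $t=e^{\epsilon\beta}$ and $s=\epsilon/2$ in Lemma \ref{lem:box}. Call $a$ \emph{slow} if $\Gamma_a(E,h)>e^{-(1-2\epsilon)\beta}$. This has probability at most $2W^Ce^{-\epsilon^2\beta/2}$. For $k=\lceil4/\epsilon^2\rceil$, the probability that there are $k$ slow sites with disjoint boxes is at most
\[
(2nW^C)^ke^{-2\beta}\le hn^{-D-4}
\]
when $K$ is large. We may assume that this occurs nowhere on the $h$-net, and that \eqref{eq:good} holds.

For $j\ge2$ with $\Psi_j>0$, let $a_j$ attain $\Psi_j$. By \eqref{eq:good}, $j\ell'\le|a_j-x_\psi|<(j+1)\ell'$. So the boxes around $a_j$ and $a_{j'}$ are disjoint when $|j-j'|\ge3$, and at most $3k$ of the $a_j$ are slow. For the others, \eqref{eq:box} gives $\Psi_j\le e^{-(1-2\epsilon)\beta}\Psi_{j-1}$. Therefore
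\[
\Psi_j\le e^{-(1-2\epsilon)\beta(j-1-3k)}.
\]
Since $\beta/\ell'=(1+o(1))/\xi(\lambda)$, this proves \eqref{eq:upper}.

\emph{Lower bound.} The idea is that an eigenvector which is too small near the lead creates a narrow resonance, and hence an improbably large flux.

Fix a site $a$, an orientation of the cycle, and $r$ with $CW^2\log n\le r\le\min(W^{2+2c_0},n/8)$. Consider the wire $J=[a-3r,a+r]$ at $z=E+ih$, where $h=e^{-2(1+\epsilon)r/\xi(E)}$. Write $G=G^{(N)}$ and $F=\im G_{aa}$. By Theorem \ref{thm:single} with $s=1+\epsilon/2$ and Lemma \ref{lem:walk}(iii), for any fixed $C_1$,
\[
\Prob\big(\Omega^c\cup\{F\ge n^{-C_1}/h\}\big)\le Cn^{2C_1}h\,e^{-\epsilon^2r/(2\xi(E))}+Ce^{-c\ph}\le hn^{-D-6}.
\]
In the last step we used both the lower and the upper bound on $r$. So we may assume that $\Omega$ holds and $F<n^{-C_1}/h$ for all $a$, all $r$, both orientations and all points of the $h$-net. We also assume \eqref{eq:upper}, with the given $\epsilon$.

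Let $a=x_\psi$, so that $|\psi(a)|\ge n^{-1/2}$, and choose a net point with $|\lambda-E|\le h$. Let $\psi_-$ and $\psi_+$ be the maxima of $|\psi|$ within distance $W$ of $a-3r$ and $a+r$, respectively. We argue as for \eqref{eq:box}. Using $\|Ge_a\|^2\le F/h$ from \eqref{eq:ward}, and $|G_{ay}|^2\le CF$ on the last $W$ sites, we get
\[
n^{-1/2}\le W^3F^{1/2}\big(h^{1/2}+h^{-1/2}\psi_-+\psi_+\big).
\]
By \eqref{eq:upper}, $\psi_-\le n^Ce^{-(1-\epsilon)(3r-W)/\xi(\lambda)}\le h$. If also $\psi_+\le h^{1/2}$, then $F\ge n^{-8}/h$, which is a contradiction for $C_1=8$. Thus $\psi_+>h^{1/2}$, and \eqref{eq:lower} follows. \qed

\subsection{Proof of Theorem \ref{thm:density}}
We use \eqref{eq:coarse} as the input to a finite-volume criterion in the style of \cite{ASFH}. Write $g_I=(H_I-E)^{-1}$. We need the a priori bound of Aizenman and Molchanov \cite{AM}, see also \cite[Chapter 8]{AW}. Since the $H_{uu}$ have densities $O(\sqrt W)$, for $s\in(0,1)$ the average over $H_{uu}$ and $H_{vv}$ alone satisfies
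\begin{equation}\label{eq:apriori}
\E_{u,v}|g_I(u,v)|^s\le C_sW^{s/2}.
\end{equation}

Now take $\ell=\lceil KW^2\log W\rceil$. The proof of \eqref{eq:coarse} is unchanged for boxes away from the endpoints, and only the $O(\ell W)$ entries that meet the box need to be truncated. So for a given $D$, and large $K$ and $p$, the following holds with probability at least $1-W^{-D}$: every solution of $H\psi=E\psi$ on $J_a$ satisfies $|\psi(a)|\le W^{-D}\max_{|y-a|\le\ell'}|\psi(y)|$.

Let $I$ be an interval containing $u$ and $v$, with $v\ge u+4\ell$. With $t=u+2\ell$,
\[
g_I(u,v)=-\sum_{w\le t<a}g_{I\cap[1,t]}(u,w)H_{wa}\,g_I(a,v).
\]
For each $a\in(t,t+W]$, the function $g_I(\cdot,v)$ is a solution on $J_a$. By \eqref{eq:apriori} and Markov's inequality, all the entries of $H$ and of the resolvents involved are at most $W^{D/4}$, except with probability $W^{C-D/8}$. Here $C$ is absolute. Outside these exceptional events, $|g_I(u,v)|\le W^{2-D/4}$. Cauchy--Schwarz and \eqref{eq:apriori} then give, for a large absolute $D$,
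\begin{equation}\label{eq:initial}
\E|g_I(u,v)|^{1/4}\le W^{-10}.
\end{equation}

If $v>u+6\ell$, put $t=u+5\ell$, $I_-=I\cap[1,t]$ and $I_+=I\cap(t+W,n]$. Two resolvent expansions give
\[
g_I(u,v)=\sum g_{I_-}(u,u_1)H_{u_1u_2}\,g_I(u_2,u_3)H_{u_3u_4}\,g_{I_+}(u_4,v),
\]
with $u_1\in(t-W,t]$, $u_2,u_3\in(t,t+W]$ and $u_4\in(t+W,t+2W]$. Average the middle factor over $H_{u_2u_2}$ and $H_{u_3u_3}$ using \eqref{eq:apriori}. The other four factors are independent, so \eqref{eq:initial} yields
\[
\E|g_I(u,v)|^{1/4}\le W^{-1}\max_{u_4}\E|g_{I_+}(u_4,v)|^{1/4}.
\]
Iterating, we obtain $\E|g_{\mathbb L}(x,y)|^{1/4}\le W^Ce^{-c|x-y|/W^2}$.

The passage to eigenvectors is standard \cite[Chapter 7]{AW}; we include it to track the dependence on $W$. For $x\ne y$, the rational function $\Phi(E)=g_{\mathbb L}(x,y)/g_{\mathbb L}(x,x)$ does not depend on $H_{xx}$. The Schur complement formula and \eqref{eq:apriori} give $\E|g_{\mathbb L}(x,x)|^{-1/4}\le W^C$. Hence $\E|\Phi(E)|^{1/8}\le W^Ce^{-c|x-y|/W^2}$.

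The spectrum is almost surely simple, because the discriminant is a nonzero polynomial in the diagonal entries. Thus $\psi_j(y)=\Phi(\lambda_j)\psi_j(x)$ whenever $\psi_j(x)\ne0$. By spectral averaging, the Lebesgue integral over $H_{xx}$ of the spectral measure at $x$ is Lebesgue measure. Therefore
\[
\E\sum_{|\lambda_j|\le2-\kappa}|\psi_j(x)|^{15/8}|\psi_j(y)|^{1/8}\le C\sqrt W\int_{|E|\le2-\kappa}\E|\Phi(E)|^{1/8}\,dE.
\]
Since $\sum_j|\psi_j(x)|^{1/8}|\psi_j(y)|^{15/8}\le1$, Cauchy--Schwarz completes the proof. \qed

\section{Appendix}
\subsection{Proof of Lemma \ref{lem:stable}}
For real $f$ supported in $I$,
\[
f\cdot(1+S)f=\tfrac12\sum_{y,w}S_{yw}(f_y+f_w)^2\ge c\|f\|^2.
\]
To see the inequality, partition the sites into intervals $Q$ of length between $W/(3M)$ and $W/M$, and use $\sum_{y,w\in Q}(f_y+f_w)^2\ge2|Q|\sum_Qf_y^2$. So the spectrum of $S_I$ lies in $[-1+c,1]$. The number $m^{-2}$ is within $O(\eta)$ of the unit circle and is bounded away from $1$. Hence $\mathcal K=(1-m^2S_I)^{-1}$ has norm $O(1)$.

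Conjugation by $e^{\alpha|\cdot-w|/W}$ changes $S_I$ by $O(\alpha)$ in norm, so the conjugate of $\mathcal K$ is also bounded for small $\alpha>0$. The columns of $S_I$ have norm $O(W^{-1/2})$. The entrywise bound now follows from
\[
\mathcal K=1+m^2S_I+m^4S_I\mathcal KS_I.
\]

Writing $m_y=m+u_y$, the equation in \eqref{eq:dyson} becomes
\[
u=\mathcal K\big(m^2v+mu(v+S_Iu)\big),
\]
with products taken pointwise. For small $c$, the matrices $\mathcal K$ and $S_I$ are bounded in the norm $\max_y|u_y|e^{c(x_*-y)/W}$. The right side is therefore a contraction on a ball of radius $C\|v\|_\infty$ in this norm. \qed

\subsection{Proof of Lemma \ref{lem:walk}}
Let $(\omega_t)$ be the chain, and let $\tau_x$ be its entrance time to $[x,\infty)$. By \eqref{eq:band} there is $k_0=k_0(M)$ such that
\begin{equation}\label{eq:doeblin}
(S_Q^{k_0})_{yw}\ge c/W\qquad\text{for every interval $Q$ of $W$ sites and all }y,w\in Q.
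\end{equation}

(i) From any site of $[x-W,x)$, the chain enters $[x,\infty)$ within $O(1)$ steps with probability at least $c$. So the expected number of visits to $[x-W,x)$ before $\tau_x$ is $O(1)$. Each visit is followed by a jump to $x$ with probability at most $M/W$, which gives $\phi_x(y)\le C/W$. If $x>W$, the chain must visit $[x-W,x)$. By \eqref{eq:doeblin} it then reaches $[x-W/M,x)$ before $\tau_x$ with probability at least $c$, and so $p_x\ge c/W$.

Let $O_t$ be the oscillation of $\phi_x$ on $[1,t]$, where $W\le t<x-k_0W$. Since $\phi_x$ is harmonic on $[1,x)$, its extrema on $[1,t]$ are attained in $(t-W,t]$. By \eqref{eq:doeblin}, the laws of $\omega_{k_0}$ started from two points of this interval share mass at least $c$. Thus $O_t\le(1-c)O_{t+k_0W}$, and iterating gives the exponential bound.

(ii) The function $\phi_x-p_x$ is harmonic on the support of $f$. By symmetry of $S$,
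\[
\sum_w(\phi_x(w)-p_x)(f-Sf)(w)=0.
\]
The terms with $w\ge x$ sum to $p_x\cJ_x(f)-(Sf)(x)$.

(iii) Label $\chi$ so that $|\chi(y)-y|\le MW$ on the wire. It is harmonic at every $y\in(W,N]$. For $x>L$, define
\[
u_x(y)=\E[\chi(\omega_{\tau_x})\mid\omega_0=y],\qquad g_x=u_x-\chi.
\]
Then $g_x$ is supported in $[1,x)$ and harmonic on $(W,x)$, and $|g_x-Sg_x|\le CW$ on $[1,W]$. The function $u_x$ is harmonic on all of $[1,x)$, so it carries no current across the cut at $x$. Hence $\cJ_x(g_x)=\cD$. Parts (i) and (ii) now give
\[
(Sg_x)(x)=p_x\cD+O(W^{-10}).
\]
By the strong Markov property, $g_{x+1}-g_x=g_{x+1}(x)\phi_x$. Since $g_{x+1}$ is harmonic at $x$ and $(S\phi_x)(x)=O(1/W)$, it follows that $g_{x+1}(x)=(1+O(1/W))(Sg_x)(x)$. Evaluating the same identity at the site $1$ gives
\[
u_{x+1}(1)-u_x(1)=\big(1+O(1/W)\big)\cD p_x^2+O(W^{-10}).
\]
We sum this and use $u_x(1)=x+O(W)$. For a wire of length $W^2$ cut from the lift, the sum and (i) show that $\cD\asymp W^2$. The stated formula follows, since $N\le\ph W^2$ and the first $L$ sites contribute $O(\ph/W)$. \qed

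\end{document}
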